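\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cP}{\mathcal{P}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\ab}{\mathrm{ab}}\newcommand{\ad}{\mathrm{ad}}\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Tr}{\mathrm{Tr}}\newcommand{\ver}{\mathrm{ver}}
\newcommand{\aug}{\mathrm{aug}}\newcommand{\sgn}{\mathrm{sgn}}\newcommand{\Gal}{\mathrm{Gal}}
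\newcommand{\Rep}{\mathrm{Rep}}\newcommand{\Eis}{\mathrm{Eis}}\newcommand{\Nm}{\mathrm{N}}
\newcommand{\e}{\mathbf{e}}\newcommand{\sw}{\mathsf{w}}\newcommand{\hL}{\widehat{\Lambda}}

\title[Noncommutative $p$-adic $L$-functions]{Noncommutative $p$-adic $L$-functions of elliptic curves over $p$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To an elliptic curve $E/\Q$ with good ordinary reduction at a prime $p\geq 5$ one can attach a cyclotomic $p$-adic $L$-function. Coates, Fukaya, Kato, Sujatha and Venjakob conjectured that over a nonabelian extension there is an element of $K_1$ which interpolates all Artin twists of $E$ at once. We construct such an element for every finite Galois $p$-extension of $\Q$, provided that $E[p]$ is irreducible and the classical $p$-adic $L$-function has $\mu$-invariant zero. The curve need not have complex multiplication, and the $p$-group and the ramification are arbitrary. We deduce integrality results and congruences for Artin-twisted $L$-values, and the noncommutative main conjecture when the relevant $L$-value over $\Q$ is a $p$-adic unit.
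\end{abstract}

\section{Introduction}

Let $E/\Q$ be an elliptic curve of conductor $N$ with good ordinary reduction at a prime $p\geq5$. We assume throughout that $E[p]$ is irreducible. Write $X^2-a_pX+p=(X-\alpha)(X-\beta)$ with $\alpha\in\Z_p^\times$, and let $\Omega_\pm$ be the N\'eron periods. For an Artin representation $\rho$ with dual $\check\rho$ and a finite set $S$ of primes other than $p$, put
\begin{equation}\label{eq:value}
\cL_S(\rho)=\frac{L^{Sp}(E,\rho,1)}{\Omega_+^{d^+(\rho)}\Omega_-^{d^-(\rho)}}\;
\varepsilon_p(\check\rho)\,\alpha^{-f_p(\rho)}\,
\frac{P_p(\check\rho,\alpha^{-1})}{P_p(\rho,\beta^{-1})}.
\end{equation}
Here the Euler factors at $S$ and $p$ are omitted from $L^{Sp}$, and $d^\pm(\rho)$ are the multiplicities of the eigenvalues $\pm1$ of complex conjugation. The symbols $\varepsilon_p$, $f_p$ and $P_p$ denote the local constant, conductor exponent and Euler polynomial at $p$. Let $\Q_\infty$ be the $\Z_p$-extension of $\Q$ and $\Gamma=\Gal(\Q_\infty/\Q)$. Mazur and Swinnerton-Dyer \cite{MSD} constructed $L_p(E)\in\Z_p[[\Gamma]]$ with $\kappa(L_p(E))=\cL_\emptyset(\kappa)$ for all characters $\kappa$ of finite order. One expects that $p\nmid L_p(E)$, that is, that $\mu=0$. This holds, for instance, if $L(E,1)/\Omega_+$ and $a_p-1$ are $p$-adic units.

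Coates, Fukaya, Kato, Sujatha and Venjakob \cite[Conjecture 5.7]{CFKSV} predicted that, as $\rho$ runs over the Artin representations of a nonabelian $p$-adic Lie extension, the numbers \eqref{eq:value} are the values of one element of $K_1$ of a localised Iwasawa algebra. They treated $\Q(E[p^\infty])$; for general extensions see \cite{FK}. The analogue for the Tate motive was proved by Ritter and Weiss \cite{RW} and by Kakde \cite{Kak} when $\mu=0$. For curves with complex multiplication there are results of Bouganis and Venjakob \cite{BV}, Bouganis \cite{BoCM} and D.~Kim \cite{Kim}.

Much less is known without complex multiplication. For the false Tate curve extension there are computations \cite{DD} and congruences due to Bouganis \cite{Bo} and to Delbourgo and Ward \cite{DW}. The latter hold modulo $p^{n+1}$, where $p^{2n}$ would be needed. One obstacle is that the twists are $L$-functions of Hilbert modular forms, whose integral periods are hard to compare with powers of $\Omega_\pm$; see \cite{TU} for quadratic base change and the integrality hypothesis in \cite{DL}. For a finite Galois $p$-extension $L/\Q$ with nonabelian group $G$, the following questions have to our knowledge remained open.
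\begin{enumerate}
\item Does the noncommutative $p$-adic $L$-function of $E$ over $L\Q_\infty$ exist?
\item Are the numbers $\cL_S(\rho)$, for $\rho$ a representation of $G$, integral at $p$, and which congruences do they satisfy?
\item Can the noncommutative main conjecture be verified over $L\Q_\infty$?
\end{enumerate}
Assuming $p\nmid L_p(E)$, we answer (1) whenever $L\cap\Q_\infty=\Q$, and (2) for all $L$. We answer (3) in a special case.

Our main result is Theorem \ref{thm:main}. Let $S$ contain the primes other than $p$ that ramify in $L$, and suppose that $p\nmid L_p(E)$. Then there are a finite unramified extension $\cO$ of $\Z_p$ and a unit $\Theta$ of $\cO[[\Gamma]]_{(p)}[G]$ such that
\[
\kappa(\det\rho(\Theta))=\cL_S(\rho\otimes\kappa)
\]
for all representations $\rho$ of $G$ and all characters $\kappa$ of $\Gamma$ of finite order.

The article is arranged as follows. In \S\ref{sec:alg} we define a ring $\cB$ of families, indexed by the subgroups of $G$, which are obtained by counting weighted fixed points. We show that units of $\cB$ satisfying the Artin formalism are reduced norms. This is a variant of the M\"obius--Wall congruences of \cite{RW}. Its new feature is that the formalism is needed only up to unknown constants, so that no periods have to be compared. In \S\ref{sec:eis} we show that products of weight one Eisenstein series over the subfields of $L$ have Fourier coefficients in $\cB$. Following Hida \cite{Hi91}, we compute their components along the base changes of $E$. In \S\ref{sec:ann} we construct Hecke operators which isolate these components and preserve $\cB$. They are the determinants of one square matrix of relations for a deformation ring over $L$. The only $R=\mathbb T$ theorem needed is the one over $\Q$. In \S\ref{sec:main} we prove the main theorem and its corollaries. We do not treat extensions that are not pro-$p$, such as $\Q(E[p^\infty])$ or the false Tate curve extension, nor the uniqueness of the class of $\Theta$.

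\subsection*{Notation and conventions}
We fix an isomorphism $\mathbb C\simeq\overline\Q_p$ and write $v_p$ for the valuation. Reciprocity maps send uniformisers to geometric Frobenius elements. We write $\cO$ for a finite unramified extension of $\Z_p$, put $\Lambda=\cO[[\Gamma]]$, and let $\hL$ be the $p$-adic completion of $\Lambda_{(p)}$. The Grothendieck group of $\overline\Q_p$-representations of $G$ is $\Rep(G)$, and $\nr_\rho(\Theta)=\det\rho(\Theta)$. The augmentation of a group ring is $\aug$.

\section{Weighted $G$-sets and reduced norms}\label{sec:alg}

In this section $p$ may be any odd prime, $G$ is a finite $p$-group and $R$ is $\Lambda$ or $\hL$. Let $\varphi$ be the endomorphism of $R$ that is the Frobenius on $\cO$ and the $p$th power on $\Gamma$. It is finite and local. For $U\leq V\leq G$ with $[V:U]=p^k$, let $\ver_V^U:R[V^\ab]\to R[U^\ab]$ be the ring homomorphism given by $\varphi^k$ on $R$ and by the transfer on $V^\ab$. For $x\in R[U^\ab]$, let $\Tr_U(x)$ be the sum of the conjugates of $x$ under $N_G(U)/U$.

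\subsection{The ring $\cB$}

\begin{definition}
A \emph{weighted $G$-set} is a finite $G$-set $Z$ with elements $w_U(\iota)\in R[U^\ab]$, for $U\leq G$ and $\iota\in Z^U$, such that
\[
w_{gUg^{-1}}(g\iota)=g\,w_U(\iota)g^{-1},\qquad w_U(\iota)=\ver_V^Uw_V(\iota)\quad(U\leq V,\ \iota\in Z^V).
\]
Its \emph{mark} is the family $\bigl(\sum_{\iota\in Z^U}w_U(\iota)\bigr)_U\in\prod_UR[U^\ab]$. We write $\cB(R)$ for the set of all marks.
\end{definition}

A weighted orbit $G/V$ is given by an arbitrary weight $x\in R[V^\ab]$ at its base point. Denote its mark by $[V,x]$. This is additive in $x$ and unchanged when $(V,x)$ is conjugated. Moreover, $[V,x]_V=\Tr_V(x)$, and $[V,x]_U=0$ unless $U$ is conjugate to a subgroup of $V$. Since $R[V^\ab]$ is a torsion-free permutation module, we have:
\begin{equation}\label{eq:ker}
\ker\Tr_V\text{ is spanned by the }x-gxg^{-1}\text{ with }g\in N_G(V).
\end{equation}
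In particular, $[V,x]=0$ if $\Tr_V(x)=0$.

\begin{lemma}\label{lem:B}
Let $b\in\cB(R)$.
\begin{enumerate}
\item $\cB(R)$ is a closed subring of $\prod_UR[U^\ab]$.
\item If $\aug(b_G)\in R^\times$ then $b\in\cB(R)^\times$.
\item If $b_V=0$ for all $V\supsetneq U$ then $b_U$ lies in the image of $\Tr_U$.
\item $\cB(\hL)\cap\prod_U\Lambda[U^\ab]=\cB(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Unions and products of weighted $G$-sets make $\cB(R)$ a ring, and $x\mapsto[G,x]$ makes it an $R$-algebra. The whole product is finite over $R$ for this structure, which gives (1). For $V\neq G$ the number of $U$-fixed points of $G/V$ is divisible by $p$. Hence $\aug(b_U)\equiv\varphi^k(\aug(b_G))\bmod p$, where $p^k=[G:U]$. So in (2) the element $b$ is a unit of the product, and therefore of the subring $\cB(R)$, over which the product is integral.

For (3), write $b=\sum[V,x_V]$ with one term for each conjugacy class of subgroups. If $V\supsetneq U$ were maximal with $[V,x_V]\neq0$, then $\Tr_V(x_V)=b_V=0$, a contradiction. Hence $b_U=\Tr_U(x_U)$.

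The image of $\Tr_U$ consists of the invariant elements whose coefficient at each $g\in U^\ab$ is divisible by the order of the stabiliser of $g$ in $N_G(U)/U$. As $p^k\hL\cap\Lambda=p^k\Lambda$, we obtain (4) by using (3) to subtract elements $[U,x]\in\cB(\Lambda)$ in decreasing order of $|U|$.
\end{proof}

\subsection{Determinants}
Let $I$ be a finite set. Suppose that each $i\in I$ has a source $s(i)$ and an end $e(i)$ in $\{1,\dots,r\}$, and a label $g_i\in G$. Put $Y=G\times\{1,\dots,r\}$. Let $Z(I)$ be the set of maps $\iota:Y\to I$ such that $s(\iota(x,j))=j$ and such that
\[
\sigma_\iota:(x,j)\mapsto(xg_i,e(i)),\qquad i=\iota(x,j),
\]
is a permutation of $Y$. Left translation makes $Z(I)$ a $G$-set.

\begin{lemma}\label{lem:leibniz}
Let $U\leq G$. For $y=(Ux,j)\in U\backslash Y$ and $i$ with $s(i)=j$, let $m(y,i)$ be an element of a commutative ring. Form the matrix whose $(y,y')$-entry is the sum of those $m(y,i)$ with $(Uxg_i,e(i))=y'$. Its determinant is
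\[
\sum_{\iota\in Z(I)^U}\sgn(\sigma_\iota)\prod_{y\in U\backslash Y}m(y,\iota(y)).
\]
\end{lemma}

\begin{proof}
A $U$-equivariant self-map of $Y$ is bijective if and only if the induced map of $U\backslash Y$ is. The two permutations have the same sign because $|U|$ is odd. So this is the Leibniz expansion.
\end{proof}

For $\Theta\in R[G]$, let $\Nm(\Theta)_U$ be the determinant of right multiplication by $\Theta$ on $R[U^\ab]\otimes_{R[U]}R[G]$. Then $\chi(\Nm(\Theta)_U)=\nr_{\Ind\chi}(\Theta)$ for every linear character $\chi$ of $U$. The next result is a form of \cite[Proposition 5]{RW}.

\begin{prop}\label{prop:norm}
We have $\Nm(\Theta)\in\cB(R)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:B}(1),(2) we may take $R=\Lambda$ and $\Theta=\sum_{i\in I}c_ig_i$, where each $c_i$ is a root of unity of $\cO$ times an element of $\Gamma$. Then $\varphi(c_i)=c_i^p$. Take $r=1$. For $\iota\in Z(I)^U$ and representatives $x_k$ of $U\backslash G$, write $\sigma_\iota(x_k)=u_kx_{k'}$ and put
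\[
w_U(\iota)=\sgn(\sigma_\iota)\prod_kc_{\iota(x_k)}u_k\in R[U^\ab].
\]
This is independent of the $x_k$. If $\iota\in Z(I)^V$, use as representatives the products of representatives of $U\backslash V$ and of $V\backslash G$. The definition of the transfer then gives $w_U(\iota)=\ver_V^Uw_V(\iota)$. By Lemma \ref{lem:leibniz}, the mark is $\Nm(\Theta)$.
\end{proof}

\subsection{A criterion for being a reduced norm}
Put $\mathcal Q=\overline\Q_p\otimes_\cO R$.

\begin{theorem}\label{thm:crit}
Let $u:\Rep(G)\to\mathcal Q^\times$ be a homomorphism. Suppose that there are $b\in\cB(R)^\times$ and $D_U\in\mathcal Q^\times$, with $D_G=1$, such that
\[
\chi(b_U)=D_U\,u(\Ind_U^G\chi)
\]
for all $U\leq G$ and all linear characters $\chi$ of $U$. Then there is $\Theta\in R[G]^\times$ with $u(\rho)=\nr_\rho(\Theta)$ for all $\rho$.
\end{theorem}

\begin{remark}
The use of the logarithm and of a central commutator below goes back to Oliver and Taylor; see \cite[Chapter 6]{Ol}.
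\end{remark}

\begin{proof}
We use induction on $|G|$. If $G$ is abelian, take $\Theta=b_G$. Otherwise there is a central commutator $z$ of order $p$: take the commutator of a noncentral element of the second centre, whose $p$th power is central, with an element not commuting with it. By Proposition \ref{prop:norm} we may divide $u$ by $\nr(\Theta')$ and $b$ by $\Nm(\Theta')$ for any $\Theta'\in R[G]^\times$.

\emph{Step 1.} Taking $z$-fixed points of weighted $G$-sets shows that the hypothesis passes to $\overline G=G/\langle z\rangle$. As units of $R[\overline G]$ lift, we may assume that $u$ is trivial on $\Rep(\overline G)$. Then $D_U=\aug(b_U)$ whenever $z\in U$. Applying $\aug$ to the weights shows that $(\aug(b_U))_U\in\cB(R)^\times$. After dividing $b$ by this element, we have
\begin{equation}\label{eq:star}
\chi(b_U)=u(\Ind\chi)\quad\text{and}\quad b_U\equiv1\bmod(1-z)\qquad\text{whenever }z\in U.
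\end{equation}
Only \eqref{eq:star} is used from now on. Note that every irreducible representation of $G$ is induced from a linear character of a subgroup containing $z$.

\emph{Step 2.} We claim that
\begin{equation}\label{eq:trace}
b_U-1\in(1-z)\Tr_U(R[U^\ab])\qquad\text{whenever }z\in U.
\end{equation}
Suppose that $b_V-1=\Tr_V(x_V)$ with $x_V\in(1-z)R[V^\ab]$ for all $V\ni z$ of order greater than $|U|$. If $z\in V'\subsetneq V$ then $\ver_V^{V'}(z)=z^{[V:V']}=1$, so $[V,x_V]_{V'}=0$. Apply Lemma \ref{lem:B}(3) to $b-1-\sum[V,x_V]$, the sum being over conjugacy classes of such $V$. We find that $b_U-1=\Tr_U(x)$ for some $x$. The image of $x$ modulo $1-z$ has trace zero. By \eqref{eq:ker} for $\overline G$, we can change $x$ so that this image vanishes. This proves the claim.

\emph{Step 3.} We have $(1-z)\Z_p[z]\simeq(1-\zeta_p)\Z_p[\zeta_p]$. Hence $(1-z)^n/n$ lies in $(1-z)\Z_p[z]$ and tends to $0$. Since the image of $\Tr_U$ is an ideal in the ring of invariants, \eqref{eq:trace} shows that $\log b_U$ lies in this image. There are unique $\vartheta_g\in\mathcal Q$, indexed by conjugacy classes, with $\log u(\rho)=\sum_{[g]}\vartheta_g\operatorname{tr}\rho(g)$.

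Fix $g$ and let $U=\langle g,z\rangle$, an abelian group. By the formula for induced characters, the coefficient of $g$ in $\log b_U$ is $[C_G(g):U]\,\vartheta_g$. The coefficient of $g$ in any element of the image of $\Tr_U$ is divisible by $[C_G(g):U]$. Hence $\vartheta_g\in R$. So $\vartheta=\sum\vartheta_g[g]$ lies in the free $R$-module $\mathcal T$ on the conjugacy classes. Its image for $\overline G$ is zero, and so $\vartheta\in(1-z)\mathcal T$.

\emph{Step 4.} We have $\log\nr_\rho(\Theta')=\operatorname{tr}\rho(\log\Theta')$ for $\Theta'\in1+(1-z)R[G]$. So the classes of the $\log\Theta'$ form a subgroup of $(1-z)\mathcal T$. It contains $(1-z)^2\mathcal T$, because $\exp$ converges on $(1-z)^2R[G]$. As $z$ is a commutator, some $a\in G$ is conjugate to $za$, and then $(1-z)[a]=0$. Given $c\in R$ and $g\in G$, put $x=c(g-a)$. This is nilpotent modulo $p$, so $y=\sum_{j\geq0}x^{p^j}$ converges. We have
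\[
\log(1+(1-z)y)\equiv(1-z)(y-y^p)\equiv(1-z)x\mod(1-z)^2,
\]
and the class of $(1-z)x$ is $(1-z)c[g]$. Hence the subgroup is all of $(1-z)\mathcal T$. Dividing by a suitable $\Theta'$ preserves \eqref{eq:star}, so we may assume that $\log u=0$.

\emph{Step 5.} Let $z\in U$ and let $\chi$ be a linear character of $U$. By \eqref{eq:trace}, $\chi(b_U)=1+(1-\chi(z))\chi(\Tr_Ux)$ for some $x$. If $U=G$ then $\chi(z)=1$. Otherwise $N_G(U)\neq U$, so $\chi(\Tr_Ux)$ lies in the maximal ideal of the local domain $R[\mu_{|G|}]$. The logarithm is injective on $1+(1-\zeta_p)^2R[\mu_{|G|}]$, which contains $\chi(b_U)^p$. Thus $\chi(b_U)$ is a $p$th root of unity, and the shape of $\chi(b_U)$ forces it to be $1$. Hence $u=1$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\widehat\Theta\in\hL[G]^\times$ and suppose that $\nr_\rho(\widehat\Theta)\in\overline\Q_p\otimes_\cO\Lambda_{(p)}$ for all $\rho$. Then some $\Theta\in\Lambda_{(p)}[G]^\times$ has the same reduced norms.
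\end{lemma}

\begin{proof}
Since $p$ is odd, all Schur indices of $G$ are $1$. So a maximal order containing $\cO[G]$ has the form $\prod_iM_{n_i}(\cO_i)$ with $\cO_i$ commutative, and $|G|$ times this order lies in $\cO[G]$. By density we may assume that $\widehat\Theta\equiv1\bmod p|G|$. Its $i$th reduced norm is then $1+p|G|x_i$, where $x_i$ lies in both $\cO_i\otimes\hL$ and $(\cO_i\otimes\Lambda_{(p)})[1/p]$, hence in $\cO_i\otimes\Lambda_{(p)}$. Take $\Theta=1+p|G|\,(\mathrm{diag}(x_i,0,\dots,0))_i$.
\end{proof}

\section{Products of Eisenstein series}\label{sec:eis}

From now on $L/\Q$ is a finite Galois $p$-extension with group $G$, and $S\not\ni p$ is a finite set containing the other ramified primes. For $U\leq G$ put $F=F_U=L^U$, a totally real field. Every subgroup of $G$ is subnormal, so cyclic base change \cite{La} attaches to $E/F$ a cuspidal representation $\Pi=\Pi_F$ of parallel weight $2$ and trivial central character. The representations of $G$ are monomial, so the numbers \eqref{eq:value} are defined for all those of $G\times\Gamma$ with finite image.

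\subsection{Auxiliary choices}
The following argument is adapted from Stevens \cite{St}.

\begin{lemma}\label{lem:psi}
Let $\Sigma_0=S\cup\{\ell:\ell\mid N\}$. There are a prime $q\notin\Sigma_0$ with $q\equiv-1\bmod p$ and an odd Dirichlet character $\psi$ modulo $q$ such that $\cL_\Sigma(\psi)$ is a $p$-adic unit, where $\Sigma=\Sigma_0\cup\{q\}$.
\end{lemma}

\begin{proof}
Let $\mathsf m:\Q\to\Z_p$ be the odd modular symbol of $E$ divided by $\Omega_-$. Its cohomology class is nonzero modulo $p$ \cite[\S3]{GV}. Put $(V_\ell\mathsf m)(x)=\mathsf m(\ell x)$ and
\[
\mathsf m'=(1-\alpha^{-1}V_p)(V_p-\alpha^{-1})\prod_{\ell\in\Sigma_0}P_\ell(E,\ell^{-1}V_\ell)\,\mathsf m,
\]
where $P_\ell(E,X)$ is the Euler polynomial. This is an odd modular symbol for some $\Gamma_1(N')$, with $N'$ divisible by $p$ and by all $\ell\in\Sigma_0$.

Its class is still nonzero modulo $p$. Indeed, suppose that a nonzero polynomial in $V_\ell$ kills a class in $\varinjlim_nH^1(X(n),\mathbb F_p)$. Then the translates of the class by the powers of $\mathrm{diag}(\ell,1)$ span a finite-dimensional space. By smoothness this space is fixed by both unipotent subgroups, hence by $\mathrm{SL}_2(\Q_\ell)$. Ihara's lemma (\cite{Ih}, \cite[Lemma 4.28]{DDT}), in which $\ell=p$ is allowed, says that such classes are Eisenstein. But $E[p]$ is irreducible.

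So $\mathsf m'(b/d)\not\equiv0$ for some element of $\Gamma_1(N')$ with second column $(b,d)$. We may change $d$ by multiples of $N'b$, so we can arrange that $d=-q$ with $q$ prime. Then $q\equiv-1\bmod N'$ and $p\nmid q-1$. By Fourier inversion, $\sum_b\psi^{-1}(b)\mathsf m'(b/q)$ is a unit for some odd $\psi$. By Birch's formula, this sum is a unit times $\cL_\Sigma(\psi)$.
\end{proof}

Fix $\Sigma$ and $\psi$. We also write $\psi$ for its composite with the norm from $F$.

For a prime $w\mid p$ of $L$ with decomposition group $G_w$, choose a sufficiently small generator $\theta$ of a normal basis of $L_w/\Q_p$. Let $\cU_w\subset\cO_{L_w}^\times$ be the product of $\exp(\Z_p[G_w]\theta)$ and the roots of unity of order prime to $p$. Make these choices compatibly with conjugation and put $\cU_L=\prod_w\cU_w$. This is a cohomologically trivial open subgroup of $\cO_{L,p}^\times$. Hence $\cU_F:=\cU_L^U$ is equal to $N_{L/F}\,\cU_L$.

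\subsection{The forms $h_\chi$}
Let $\e$ be the standard character of $\mathbb A_\Q/\Q$ composed with the trace, and let $\mathfrak d$ be the different of $F$. Additive measures are self-dual. Put $d(y)=\mathrm{diag}(y,1)$, let $n(x)$ and $\bar n(x)$ be the upper and lower unipotent matrices, and let $\sw=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. A holomorphic form $h$ of parallel weight $k$ has Fourier coefficients $c(y,h)$, for $y$ a finite idele. They are defined by writing the nonconstant part of $h(n(x)d(y))$, for $y_\infty\gg0$, as
\[
|y|^{k/2}\sum_{\xi\gg0}c(\xi y_f,h)\,e^{-2\pi\Tr(\xi y_\infty)}\,\e(\xi x).
\]

Let $\omega$ be a totally odd Hecke character of finite order and let $\phi$ be a Schwartz function on $\mathbb A_{F,f}^2$. Define $\Phi$ by $\Phi_f(x,x')=\int\phi(x,u)\e(ux')\,du$, and by $\Phi_v(x,x')=\frac12(x+ix')e^{-\pi(x^2+x'^2)}$ at the real places. Let $\Eis(\omega,\phi)$ be the value at $s=1/2$ of the Eisenstein series of the section
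\[
f(g)=|\det g|^s\int\Phi((0,t)g)\,\omega(t)|t|^{2s}\,d^\times t
\]
(see \cite[\S19]{Ja}). It is holomorphic of weight one, has central character $\omega^{-1}$, and satisfies
\[
c(y,\Eis(\omega,\phi))=\int\phi(y/u,u)\,\omega^{-1}(u)\,d^\times u.
\]
If the component $\phi_p$ is supported on pairs of units, its constant term vanishes on the upper triangular matrices. Outside $\Sigma p$ we always take $\phi_v=1_{\cO_v^2}$. Outside $\Sigma$ the group $\cO_v^\times$ has volume $1$.

Let $\chi$ be a linear character of $U\times\Gamma$ of finite order, regarded as a Hecke character of $F$. It has odd order, and so is trivial on $-1$ at every place. Put $\omega=\chi\psi$. Let
\[
g_\chi=\chi(\det)\cdot\Eis(\chi\psi^{-1},\phi'),
\]
where $\phi'_{\Sigma p}(x,u)$ is a constant times $\chi^{-1}(x)\psi^{-1}(u)$ on the pairs of units with $(xu)_p\in\cU_F$, and is zero elsewhere. We choose the constant so that the Kirillov function of $g_\chi$ is $1_{\cO_v^\times}$ at $v\mid\Sigma$ and $1_{\cU_F}$ at $p$.

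Above $\Sigma$ only finitely many functions $\phi'_v$ occur as $U$ and $\chi$ vary. So we can fix a product $M$ of powers of the primes in $\Sigma$ with the following properties, for all $U$, $\chi$ and $v\mid\Sigma$. The set $1+M\mathfrak d_v^{-1}$ is a group of units on which $\omega$ is trivial. The group $\bar n(M\cO_v)$ fixes $g_\chi$, and it fixes the vector of $\Pi_v$ with Kirillov function $1_{\cO_v^\times}$. Now give $1+M\cO_v$ volume $1$ for $v\mid\Sigma$, and put
\[
\phi_v(x,u)=\begin{cases}1_{M\cO_v}(x)\,1_{M^{-1}\cO_v}(u)\,\e(-u)&\text{if }v\mid\Sigma,\\
1_{\cO_v^\times}(x)\,1_{\cO_v^\times}(u)\,\omega(u)&\text{if }v\mid p.\end{cases}
\]

\begin{definition}
We set $h_\chi=g_\chi\cdot\Eis(\omega,\phi)$.
\end{definition}

This form has weight $2$ and trivial central character. It is spherical outside $\Sigma p$, has level independent of $\chi$ above $\Sigma$, and is invariant under $d(\cO_\Sigma^\times)$, $d(\cU_F)$ and $n(\cO_p)$. Write $[y]$ for the part of the ideal of $y$ that is prime to $\Sigma p$. Multiplying Fourier expansions gives
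\begin{equation}\label{eq:coeff}
c(y,h_\chi)=\sum_{(\xi,\mathfrak b,\mathfrak c,u)\in Q_F(y)}\chi(\mathfrak b)\,\psi([\xi y]\mathfrak b^{-1})\,\omega^{-1}(\mathfrak c)\,\omega^{-1}(u)\,\e(-u).
\end{equation}
Here $Q_F(y)$ is the finite set of quadruples such that:
\begin{itemize}
\item $\xi\in F$ and $0\ll\xi\ll1$;
\item $(\xi y)_\Sigma\in\cO_\Sigma^\times$, $(\xi y)_p\in\cU_F$ and $((1-\xi)y)_p\in\cO_p^\times$;
\item $\mathfrak b$ and $\mathfrak c$ are integral ideals dividing $[\xi y]$ and $[(1-\xi)y]$, respectively;
\item $u\in F_\Sigma^\times/(1+M\cO_\Sigma)$, with $u\in M^{-1}\cO_\Sigma$ and $((1-\xi)y)_\Sigma/u\in M\cO_\Sigma$.
\end{itemize}
From now on $\cO$ contains $\mu_M$ and the values of $\psi$.

\subsection{Congruences}
Let $\ell_1,\dots,\ell_r\notin\Sigma\cup\{p\}$ be primes that split completely in $L$, and let $\cP$ be the set of primes of $L$ above them. The primes of $F_U$ above them form the set $U\backslash\cP$.

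\begin{definition}\label{def:family}
A family of polynomials $t_U\in\Z_p[X_v:v\in U\backslash\cP]$ is a \emph{fixed point family} if, modulo each power of $p$, it has the form
\[
t_U=\sum_{\iota\in Z^U}\sgn(\iota)\prod_{v\in U\backslash\cP}X_v^{\nu(\iota)(v)}
\]
for a finite $G$-set $Z$ and $G$-maps $\sgn:Z\to\{\pm1\}$ and $\nu:Z\to\N^\cP$.
\end{definition}

We write $t_U(T)$ for the result of substituting the Hecke operator $T_v$ for $X_v$. In $c(p^n,h)$, the symbol $p^n$ denotes the idele that is $p^n$ above $p$ and $1$ elsewhere.

\begin{prop}\label{prop:cong}
Let $(t_U)$ be a fixed point family and let $n\geq0$. There is $b^{(n)}\in\cB(\Lambda)$ such that $\chi(b^{(n)}_U)=c(p^n,t_U(T)h_\chi)$ for all $U$ and $\chi$.
\end{prop}

\begin{proof}
In \eqref{eq:coeff}, replace $\chi$ by the reciprocity map to $U^\ab\times\Gamma$. Each quadruple then acquires a weight in $\Lambda[U^\ab]$.

If $y$ is an idele of $F_U$ then $Q_L(y)^U=Q_{F_U}(y)$. For the ideals, this holds because $L/\Q$ is unramified outside $\Sigma p$. For $u$, it holds because $1+M\cO_{L,\Sigma}$ has pro-order prime to $p$, so that its $H^1$ vanishes. The weights are compatible with conjugation and with $\ver$. Indeed, inclusion of ideles corresponds to the transfer. It raises the $\Gamma$-component and the values of $\psi$ and $\e$ to the power $[V:U]$, and these values are roots of unity of order prime to $p$.

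For $v\mid\ell_j$, the Hecke relations give $T_v^\nu=\sum_{k\leq\nu}\#B_j(\nu,k)\,T_{v^k}$ for finite sets $B_j(\nu,k)$ depending only on $j$, $\nu$ and $k$. For $k\in\N^\cP$, let $y(k)$ be $p^n$ times the idele with component $\ell_j^{k_w}$ at $w\mid\ell_j$. Since $\cB(\Lambda)$ is closed, we may assume that $t$ is given exactly by $(Z,\sgn,\nu)$. Consider the $G$-set of tuples consisting of
\[
\iota\in Z,\quad k\in\N^\cP,\quad\text{an element of }\prod_j\prod_{w\mid\ell_j}B_j(\nu(\iota)(w),k_w),\quad\text{an element of }Q_L(y(k)).
\]
Weight a tuple by $\sgn(\iota)$ times the weight of its quadruple. The mark is the required element.
\end{proof}

\subsection{The component along $\Pi$}
Let $h_\chi^\Pi$ be the $\Pi$-isotypic component of $h_\chi$. Write $L(\ad,s)=L(\mathrm{Sym}^2E,s+1)$.

\begin{prop}\label{prop:RS}
There are constants $C_U$, independent of $\chi$, such that $p$-adically
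\[
\lim_{n\to\infty}\alpha^{-n[F:\Q]}\,c(p^n,h_\chi^\Pi)=C_U\,\cL_\Sigma(\Ind\chi).
\]
Up to a $p$-adic unit,
\[
C_G^{-1}=[\Z_p^\times:\cU_\Q]\,(1-\alpha^2)\,\frac{L^\Sigma(\ad,1)}{\pi i\,\Omega_+\Omega_-}.
\]
\end{prop}

\begin{proof}
Let $\mathsf v\in\Pi$ be the following vector, with Whittaker function $\prod W_v$. It is spherical outside $\Sigma p$. Its Kirillov function is $1_{\cO_v^\times}$ at $v\mid\Sigma$ and $1_{p^n\cO_v^\times}$ at $v\mid p$. At real places it has weight $-2$, with $W_v(d(-y))=ye^{-2\pi y}$ for $y>0$. Let $W'_v$ be the Whittaker functions of $g_\chi$. In the integrals over $y$ below, $\cO_v^\times$ has volume $1$ at every finite place. Products are over the places above $\Sigma$, $p$ and $\infty$.

The Rankin--Selberg unfolding \cite[\S19]{Ja} gives
\[
\int_{[\mathrm{PGL}_2]}h_\chi\mathsf v=L^{\Sigma p}(E/F,\chi,1)\,L^{\Sigma p}(E/F,\psi,1)\prod_v\Psi_v,
\]
where
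\[
\Psi_v=\iint f_v(\bar n(x))\,W_v(d(-y)\bar n(x))\,W'_v(d(y)\bar n(x))\,|y|^{-1/2}\,d^\times y\,dx.
\]
Taking the residue of the corresponding integral for $\Pi\times\Pi$, with the same measures, gives
\[
\int_{[\mathrm{PGL}_2]}\mathsf v''\mathsf v=\varkappa_F\,L^{\Sigma p}(\ad\,\Pi,1)\prod_v\int W''_v(d(y))W_v(d(-y))\,d^\times y
\]
for $\mathsf v''\in\Pi$ spherical outside $\Sigma p$. Here $\varkappa_F\neq0$ depends only on $F$, and $\varkappa_\Q=2$. Take $\mathsf v''=h_\chi^\Pi$. Its Kirillov function is invariant under $\cO_\Sigma^\times$. Near $0$ it is also invariant under $\cO_p^\times$, since $\Pi$ is unramified above $p$. So for large $n$ the last product equals $(16\pi^2)^{-[F:\Q]}\,|p^n|\,c(p^n,h_\chi^\Pi)$. It remains to compute the $\Psi_v$.

\emph{Real places.} We have $f_v(1)=i/2\pi$. The $x$-integral contributes $\int dx/(1+x^2)=\pi$ and the $y$-integral contributes $1/4\pi$. So $16\pi^2\Psi_v=2\pi i$.

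\emph{Places above $\Sigma$.} Here $\Phi_v$ is a constant times the characteristic function of $M\cO_v\times(1+M\mathfrak d_v^{-1})$. By the choice of $M$, the number $\Psi_v$ is independent of $\chi$. If $F=\Q$ it is a power of the residue characteristic.

\emph{Places above $p$.} Let $\mu$ be the unramified character of $\Q_p^\times$ with $\mu(p)=\alpha/\sqrt p$, and put $\mu_v=\mu\circ N_{F_v/\Q_p}$. Then $\Pi_v$ is induced from $(\mu_v,\mu_v^{-1})$. We may replace $\bar n(x)$ by $\sw n(x)$ in $\Psi_v$. The definition of $\phi_v$ gives
\[
f_v(\sw n(x))=\int_{\cO_v^\times}\omega(u)\e(ux)\,du,
\]
which has compact support in $x$. For large $n$, these $n(x)$ fix $W_v$. By Fourier inversion, $\widetilde W=\int f_v(\sw n(x))\,n(x)W'_v\,dx$ has Kirillov function $\omega\cdot1_{\cU_v}$, where $\cU_v$ is the component of $\cU_F$ at $v$.

Let $W^0\in\Pi_v$ have Kirillov function $1_{\cO_v^\times}$. Then $W_v(d(-y)\sw)=W^0(d(-yp^n)\sw)$. For small $y$ we have
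\[
W^0(d(y)\sw)=|y|^{1/2}\bigl(A_v^+\mu_v(y)+A_v^-\mu_v^{-1}(y)\bigr)
\]
with $A_v^\pm$ independent of $\chi$. As $\widetilde W(d(y)\sw)$ vanishes for large $y$, we obtain, for large $n$,
\[
|p^n|_v^{-1}\Psi_v=A_v^+I_v^+\alpha^{n[F_v:\Q_p]}+A_v^-I_v^-\beta^{n[F_v:\Q_p]},\qquad
I_v^\pm=\int\widetilde W(d(y)\sw)\mu_v^{\pm1}(y)\,d^\times y.
\]
Only the first term survives in the $p$-adic limit. The local functional equation \cite[Theorem 2.18]{JL} gives
\[
I_v^+=\mathrm{vol}(\cU_v)\,\gamma(\tfrac12,\chi_v^{-1}\mu_v^{-1})\,\gamma(\tfrac12,\psi_v^{-1}\mu_v^{-1}).
\]
Put $\rho=\Ind\chi$. Since $\gamma$-factors are inductive in degree zero, $\prod_{v\mid p}\gamma(\frac12,\chi_v^{-1}\mu_v^{-1})$ is a constant independent of $\chi$ times
\[
\gamma(\tfrac12,\check\rho\otimes\mu^{-1})=\varepsilon_p(\check\rho)\,\alpha^{-f_p(\rho)}\,P_p(\check\rho,\alpha^{-1})/P_p(\rho,\beta^{-1}).
\]
This proves the first assertion.

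Now let $F=\Q$. The functional equation also gives
\[
\int W^0(d(y)\sw)|y|^{s-1/2}\,d^\times y=L(s,\Pi_p)/L(1-s,\Pi_p).
\]
Comparing residues at $p^s=\mu(p)$ yields $A_p^+=(1-p^{-1})(1-\alpha/p\beta)/(1-\beta/\alpha)$. Hence
\[
\frac{A_p^+}{L^{\Sigma p}(\ad,1)}=\frac1{(1-\beta/\alpha)(1-\alpha^{-2})\,L^\Sigma(\ad,1)}.
\]
The factors involving $\psi$ combine to give $\Omega_-\cL_\Sigma(\psi)$. Since $\cL_\Sigma(\psi)$ and $1-\beta/\alpha$ are units, the formula for $C_G$ follows.
\end{proof}

\section{An equivariant annihilator}\label{sec:ann}

\subsection{A deformation ring}
Let $\varrho_E$ be the Galois representation on $T_pE$. Its reduction $\bar\varrho$ stays absolutely irreducible on $G_L$, because $[L:\Q]$ is odd. For $w\mid p$ the mod $p$ cyclotomic character is ramified over $L_w$, because $[L_w:\Q_p]$ is a power of $p$. So the two characters of $\bar\varrho|_{G_{L_w}}$ are distinct.

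Hence there is a universal ring $\cR$ (cf.\ \cite[Chapter 1]{Wi95}) for the deformations of $\bar\varrho|_{G_L}$ with the following properties. They are unramified outside $\Sigma p$ and have cyclotomic determinant. At each $w\mid p$ they have a free quotient of rank one whose character is trivial on $\cU_w$. The ring $\cR$ is a complete noetherian local $\Z_p$-algebra, topologically generated by traces, and $G$ acts on it. Let $\wp$ be the kernel of the map $\cR\to\Z_p$ given by $\varrho_E$.

Put $A=\ad^0(T_pE)\otimes\Q_p/\Z_p$. Let $H^1_\Sigma$ be the group of classes in $H^1(\Q,A)$ that are unramified outside $\Sigma p$ and satisfy the finite condition of Bloch and Kato at $p$. We need the following form of the Bloch--Kato formula for the adjoint motive, due to Wiles \cite{Wi95} and to Diamond, Flach and Guo \cite[Theorems 0.1 and 0.2]{DFG}. Suppose that $p\nmid2N$, that $\Sigma\not\ni p$ contains the primes dividing $N$, and that $\bar\varrho$ is absolutely irreducible over the quadratic subfield of $\Q(\mu_p)$. Then
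\begin{equation}\label{eq:DFG}
v_p(\#H^1_\Sigma)=v_p\bigl(L^\Sigma(\ad,1)/\pi i\,\Omega_+\Omega_-\bigr).
\end{equation}
The last hypothesis holds in our case. Otherwise $\bar\varrho$ would be isomorphic to its twist by the quadratic character of conductor $p$, and restriction to inertia at $p$ would force $p=3$.

\begin{lemma}\label{lem:cot}
The module of coinvariants $(\wp/\wp^2)_G$ is finite, and its order has valuation at most $-v_p(C_G)$.
\end{lemma}

\begin{proof}
Let $A^0\subset A$ be the submodule preserving the ordinary line. Its action on the unramified quotient of $T_pE$ gives a map $A^0\to\Q_p/\Z_p$. For $K\in\{\Q,L\}$, let $\mathrm{Sel}(K)\subset H^1(K,A)$ consist of the classes that are unramified outside $\Sigma p$ and satisfy the following condition at each $w\mid p$: the class comes from $H^1(K_w,A^0)$, and the resulting homomorphism $K_w^\times\to\Q_p/\Z_p$ kills the component of $\cU_K$ at $w$. The Pontryagin dual of $\wp/\wp^2$ is $\mathrm{Sel}(L)$, compatibly with the action of $G$.

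We have $A^{G_L}=0$, so restriction identifies $H^1(\Q,A)$ with $H^1(L,A)^G$. Also $(A/A^0)^{G_{L_w}}=0$, so $H^1(\Q_p,A/A^0)\to H^1(L_w,A/A^0)$ is injective. Since $\cU_\Q=N_{L/\Q}\,\cU_L$, it follows that $\mathrm{Sel}(L)^G=\mathrm{Sel}(\Q)$.

The classes in $\mathrm{Sel}(\Q)$ whose homomorphism kills all of $\Z_p^\times$ form a subgroup of index at most $[\Z_p^\times:\cU_\Q]$. This subgroup is the usual ordinary Selmer group. At $p$, the ordinary condition contains the finite condition with index at most $\#\Z_p/(1-\alpha^2)$ (\cite[Proposition 1.9]{Wi95}, \cite[Proposition 2.27]{DDT}). Now combine \eqref{eq:DFG} with Proposition \ref{prop:RS}.
\end{proof}

\subsection{The Hecke operators}
Let $\mathbf U_p$ be the operator with $c(y,\mathbf U_ph)=c(py,h)$ for $y$ integral at $p$, where only the components of $y$ above $p$ are multiplied. Fix $m$ with $1+p^m\cO_{L,p}\subset\cU_L$. Let $\mathsf M_U$ be the finite-dimensional space of holomorphic forms over $F_U$ of weight $2$ and trivial central character with the following level. Outside $p$ it is the common level of the $h_\chi$. At $p$ it is the group of $\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)\in\mathrm{GL}_2(\cO_p)$ with $p^m\mid c$ and $a/d\in\cU_F$. As usual $\mathbf U_p$ lowers the exponent of $p$ in the level until it reaches $m$. So $\mathbf U_p^nh_\chi\in\mathsf M_U$ for large $n$.

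The space $\mathsf M_U$ is the direct sum of eigenspaces $\mathsf M_{U,\lambda}$ for the $T_v$ with $v\nmid\Sigma p$. Each $\lambda$ has a Galois representation $\varrho_\lambda$, unramified outside $\Sigma p$ and with cyclotomic determinant \cite{Ta}. Let $\mathcal E_U$ be the finite set of those $\lambda$ which are Eisenstein, or for which $\mathbf U_p$ has a unit eigenvalue on $\mathsf M_{U,\lambda}$. On the other eigenspaces $\mathbf U_p$ is $p$-adically topologically nilpotent.

If $\lambda\in\mathcal E_U$ is cuspidal then it is nearly ordinary. By \cite[Theorem 2]{Wi88} and \cite{Hi89}, at each $v\mid p$ the representation $\varrho_\lambda$ then has a quotient of rank one whose character on $\cO_v^\times$ is given by the diamond operators. This character is trivial on $\cU_v$. Consequently, if $\lambda\in\mathcal E_U$ and $\bar\varrho_\lambda|_{G_L}\simeq\bar\varrho|_{G_L}$, then $\varrho_\lambda|_{G_L}$ defines a homomorphism $\cR\to\overline\Z_p$. We call such $\lambda$ \emph{congruent}.

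\begin{prop}\label{prop:ann}
There are primes $\ell_1,\dots,\ell_r\notin\Sigma\cup\{p\}$, completely split in $L$, and a fixed point family $(t_U)$ such that:
\begin{enumerate}
\item $t_U(T)$ annihilates $\mathsf M_{U,\lambda}$ for each $\lambda\in\mathcal E_U$ other than the system of $\Pi_{F_U}$;
\item the eigenvalue $t_G(E)$ of $t_G(T)$ on $\Pi_\Q$ satisfies $v_p(t_G(E)\,C_G)\leq0$.
\end{enumerate}
\end{prop}

\begin{remark}
For $G=1$, the element $t_G$ is the determinant familiar from Wiles's numerical criterion \cite{dSRS}. In general we choose a square matrix of relations over the group ring and obtain annihilators from its determinants, as for noncommutative Fitting invariants (\cite{Ni}, \cite[\S3.7]{JN}). No denominators arise here, because we specialise to permutation representations before taking determinants.
\end{remark}

\begin{proof}
By Chebotarev's theorem we can choose the $\ell_k$ with two properties. First, the traces of Frobenius at the primes in $\cP$ generate $\cR$ topologically. Second, for each $U$ and each $\lambda\in\mathcal E_U$ that is not congruent, one of the numbers $\lambda(T_v)-a_{\ell_k}$ with $v\mid\ell_k$ is a $p$-adic unit.

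Fix primes $w_k\mid\ell_k$ of $L$, and put $x_{k,g}=X_{gw_k}-a_{\ell_k}$. Sending $X_w$ to the trace of Frobenius at $w$ gives a $G$-equivariant surjection $\Z_p[[x_{k,g}]]\to\cR$. Let $J$ be its kernel. Then $\wp/\wp^2$ is the quotient of $\Z_p[G]^r$ by the linear parts of the elements of $J$. So $(\wp/\wp^2)_G$ is the quotient of $\Z_p^r$ by their augmentations, which form a lattice of rank $r$ by Lemma \ref{lem:cot}. Choose $f_1,\dots,f_r\in J$ giving a basis of this lattice, and write
\[
f_j=\sum_{k,g}A_{j,k,g}\,x_{k,g}.
\]

Each $\lambda\in\mathcal E_U$ gives a point of $\overline\Z_p^{\,\cP}$, whose coordinate at $w$ is $\lambda(T_v)$ for the prime $v$ below $w$. Let $\Xi$ be the finite set consisting of these points for all $U$, their $G$-conjugates, and the point of $E$. The image of $\Z_p[X_w:w\in\cP]$ in $\prod_\Xi\overline\Z_p$ is finite over $\Z_p$, and so is the product of its localisations. We may therefore replace each power series $A_{j,k,g}$ by a polynomial over $\Z_p$ which has the same values at the points of $\Xi$ congruent to that of $E$, and which vanishes at the others.

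Let $\mathrm{pr}_U$ be the map $X_w\mapsto X_{Uw}$. Let $\mathbf A_U$ be the matrix indexed by $U\backslash G\times\{1,\dots,r\}$ whose entry in row $(Ux,j)$ and column $(Ux',k)$ is
\[
\sum_{g\,:\,Uxg=Ux'}\mathrm{pr}_U(x\cdot A_{j,k,g}).
\]
Put $t_U=\det\mathbf A_U$.

Modulo any power of $p$, each $A_{j,k,g}$ is a sum of monic monomials, with repetitions. Let $I$ index all these monomials $m_i$. A monomial of $A_{j,k,g}$ has source $j$, end $k$ and label $g$. For $\iota\in Z(I)$, let $\nu(\iota)$ be the exponent of $\prod_{(x,j)\in Y}x\cdot m_{\iota(x,j)}$. If $\iota$ is fixed by $U$, then the exponent of $X_w$ in this product equals that of $X_{Uw}$ in $\prod_{(Ux,j)}\mathrm{pr}_U(x\cdot m_{\iota(x,j)})$. By Lemma \ref{lem:leibniz}, $(t_U)$ is a fixed point family.

Let $\lambda\in\mathcal E_U$. If $\lambda$ is not congruent then $\mathbf A_U(\lambda)=0$. Suppose that $\lambda$ is congruent. Then all the $x\cdot f_j\in J$ vanish at $\lambda$. This says that $\mathbf A_U(\lambda)$ kills the column vector $(\lambda(T_v)-a_{\ell_k})_v$. So either $t_U(\lambda)=0$ or this vector is zero. In the second case $\lambda$ and $E$ define the same point of $\cR$. Then $\varrho_\lambda$ is a twist of $\varrho_E|_{G_F}$ by a character of $U$. Its square is trivial, by comparison of determinants, and so it is trivial. Thus $\lambda$ is the system of $\Pi_F$, which proves (1).

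Finally, the rows of $\mathbf A_G(E)$ are the chosen basis of the lattice. So $t_G(E)$ is a unit times $\#(\wp/\wp^2)_G$, and (2) follows from Lemma \ref{lem:cot}.
\end{proof}

\section{Noncommutative $p$-adic $L$-functions}\label{sec:main}

\subsection{Existence}

\begin{theorem}\label{thm:main}
Let $E/\Q$ be an elliptic curve with good ordinary reduction at $p\geq5$, such that $E[p]$ is irreducible and $p\nmid L_p(E)$. Let $L/\Q$ be a finite Galois $p$-extension with group $G$. Let $S\not\ni p$ be a finite set of primes containing the other primes that ramify in $L$. Then for a suitable finite unramified extension $\cO$ of $\Z_p$ there is $\Theta\in\Lambda_{(p)}[G]^\times$ such that
\[
\kappa(\nr_\rho(\Theta))=\cL_S(\rho\otimes\kappa)
\]
for all representations $\rho$ of $G$ and all characters $\kappa$ of $\Gamma$ of finite order.
\end{theorem}

\begin{remark}
The ring $\Lambda_{(p)}[G]$ is the localisation of $\cO[[G\times\Gamma]]$ at the canonical Ore set of \cite{CFKSV}. If $L\cap\Q_\infty=\Q$ then $G\times\Gamma=\Gal(L\Q_\infty/\Q)$. In this case the class of $\Theta$ in $K_1$ is the conjectured $p$-adic $L$-function, with coefficients in $\cO$. To match the convention of \cite[\S1]{BV}, apply $g\mapsto g^{-1}$.
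\end{remark}

\begin{proof}
Take $(t_U)$ as in Proposition \ref{prop:ann} and $b^{(n)}$ as in Proposition \ref{prop:cong}. The elements $\Nm(\alpha^{-n})\,b^{(n)}$ lie in the compact ring $\cB(\Lambda)$. Let $b$ be a limit point.

We have $\chi(b^{(n)}_U)=c(1,\mathbf U_p^nt_U(T)h_\chi)$. Decompose $\mathbf U_p^{n_0}h_\chi\in\mathsf M_U$ into eigencomponents, for some large $n_0$. Those outside $\mathcal E_U$ contribute nothing as $n\to\infty$. Those in $\mathcal E_U$, apart from $\Pi$, are killed by $t_U(T)$. So Proposition \ref{prop:RS} gives
\begin{equation}\label{eq:key}
\chi(b_U)=D_U\,\cL_\Sigma(\Ind\chi),\qquad D_U:=t_U(E)\,C_U,
\end{equation}
for all linear characters $\chi$ of $U\times\Gamma$ of finite order.

For a prime $\ell\neq p$, let $\gamma_\ell\in\Gamma$ be its Frobenius. Taking $U=G$ and $\chi=\kappa$ in \eqref{eq:key}, we find that
\[
\aug(b_G)=D_G\,L_p(E)\prod_{\ell\in\Sigma}P_\ell(E,\ell^{-1}\gamma_\ell).
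\]
The factors after $D_G$ lie in $\Z_p[[\Gamma]]$ and are not divisible by $p$. Hence $D_G\in\cO$, and $D_G$ is a unit by Proposition \ref{prop:ann}(2). After dividing $b$ by $\Nm(D_G)$ we may assume that $D_G=1$. By Lemma \ref{lem:B}(2) we have $b\in\cB(\hL)^\times$. In particular, every $D_U$ is nonzero.

Every irreducible representation $\rho$ of $G$ is induced from a linear character. So by \eqref{eq:key} there is a unique $u(\rho)\in\overline\Q_p\otimes_\cO\Lambda$ with $\kappa(u(\rho))=\cL_\Sigma(\rho\otimes\kappa)$ for all $\kappa$, and it is nonzero. Since \eqref{eq:value} is multiplicative in $\rho$, the homomorphism $u$ on $\Rep(G)$ with these values satisfies the hypothesis of Theorem \ref{thm:crit} with $R=\hL$. That theorem and Lemma \ref{lem:descent} give the result with $\Sigma$ in place of $S$.

Finally, let $\ell\in\Sigma\setminus S$. It is unramified in $L$, and so has a Frobenius element $\phi_\ell\in G\times\Gamma$. The element $P_\ell(E,\ell^{-1}\phi_\ell)$ is a unit of the local ring $\Lambda_{(p)}[G]$. Its value at $\rho\otimes\kappa$ is the reciprocal of the Euler factor of $L(E,\rho\otimes\kappa,s)$ at $\ell$ and $s=1$, and is nonzero by the Hasse bound. Dividing by these elements completes the proof.
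\end{proof}

\subsection{Integrality and congruences}
We keep the hypotheses of Theorem \ref{thm:main}, and enlarge $\cO$ so that its residue field has more than $|G|$ elements. Let $\mathfrak p$ be the maximal ideal of $\cO[\mu_{|G|}]$. As in \cite[\S3.4]{JN}, let $\mathcal I$ be the module over the centre of $\cO[G]$ generated by the reduced norms of all square matrices over $\cO[G]$.

\begin{corollary}\label{cor:int}
The following assertions hold.
\begin{enumerate}
\item For every $\rho$ we have $\nr_\rho(\Theta)\in\Lambda[\mu_{|G|}]$ and $\nr_\rho(\Theta)\equiv\aug(\Theta)^{\dim\rho}\bmod\mathfrak p$. In particular, $\cL_S(\rho)$ is $p$-integral and $\cL_S(\rho)\equiv\cL_S(\mathbf 1)^{\dim\rho}\bmod\mathfrak p$.
\item The $p$-adic $L$-function $\nr_\rho(\Theta)$ has $\mu$-invariant zero. Its $\lambda$-invariant is $\dim\rho$ times that of $\aug(\Theta)$.
\item We have $\sum_\rho\cL_S(\rho)e_\rho\in\mathcal I$, where $e_\rho$ runs over the central idempotents of the irreducible representations of $G$.
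\end{enumerate}
\end{corollary}

\begin{remark}
Part (2) is an analytic Kida formula. For abelian extensions see \cite{PW}, and for related work on solvable extensions see \cite{De}. By (3), the denominator ideal $\mathcal H(\cO[G])$ multiplies $\sum\cL_S(\rho)e_\rho$ into the centre of $\cO[G]$. The lower bounds for this ideal in \cite[\S6]{JN} turn this into explicit congruences.
\end{remark}

\begin{proof}
If $S\supset\Sigma$, then $\nr_\rho(\Theta)\in\overline\Q_p\otimes\Lambda$ by the proof above. For general $S$ the same holds because the cyclotomic $p$-adic $L$-function of the nearly ordinary representation $\Pi_F\otimes\chi$ is a bounded measure \cite{Di}. As $\nr_\rho(\Theta)$ also lies in $\Lambda_{(p)}[\mu_{|G|}]$, it lies in $\Lambda[\mu_{|G|}]$. Modulo $\mathfrak p$ the representation $\rho$ is unipotent. This gives (1) and (2).

The reduced norm of $\sum_gX_gg$ is a polynomial in the $X_g$ of degree at most $|G|$. By Lagrange interpolation its coefficients are $\cO$-linear combinations of its values on $\cO[G]$, and so lie in $\mathcal I$. Hence the reduced norm of $\Theta$ lies in $\mathcal I\otimes_\cO\Lambda_{(p)}$. By (1) it also lies in $\mathcal I\otimes_\cO\Lambda[1/p]$, and therefore in $\mathcal I\otimes_\cO\Lambda$. Evaluating at the trivial character of $\Gamma$ gives (3).
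\end{proof}

\subsection{A case of the main conjecture}

\begin{corollary}\label{cor:unit}
Suppose that $\cL_S(\mathbf1)=(1-\alpha^{-1})^2L^S(E,1)/\Omega_+$ is a $p$-adic unit. Then one can take $\Theta\in\Lambda[G]^\times$, and so $L(E,\rho\otimes\kappa,1)\neq0$ for all $\rho$ and $\kappa$. If moreover $\bar\varrho$ is surjective, then the $p$-primary Selmer group of $E$ over $L\Q_\infty$ vanishes. Thus, when $L\cap\Q_\infty=\Q$, the main conjecture \cite[Conjecture 5.8]{CFKSV} holds for $E$ over $L\Q_\infty$, both sides being trivial.
\end{corollary}

\begin{proof}
The hypothesis implies that $L_p(E)$ and the $P_\ell(E,\ell^{-1})$ with $\ell\in S$ are units. In particular, Theorem \ref{thm:main} applies. By Corollary \ref{cor:int}(1), each $\Nm(\Theta)_U$ lies in $\Lambda[U^\ab][1/p]\cap\hL[U^\ab]=\Lambda[U^\ab]$. By Proposition \ref{prop:norm} and Lemma \ref{lem:B}(2),(4), we have $\Nm(\Theta)\in\cB(\Lambda)^\times$. Theorem \ref{thm:crit} with $R=\Lambda$ gives the first assertion.

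Suppose that $\bar\varrho$ is surjective. Kato's divisibility \cite[Theorem 17.4]{Ka} shows that the dual Selmer group over $\Q_\infty$ has $\lambda=\mu=0$. A prime $\ell\neq p$ that ramifies in $L$ satisfies $\ell\equiv1\bmod p$. As $P_\ell(E,\ell^{-1})$ is a unit, $E$ does not have split multiplicative reduction at $\ell$, and if it has good reduction then $p\nmid\#E(\mathbb F_\ell)$. So no prime contributes to the formula of Hachimori and Matsuno \cite[Theorem 3.1]{HM}, and $\lambda=\mu=0$ over $L\Q_\infty$ as well. Since $E(L)[p]=0$, the dual Selmer group has no nonzero finite submodule \cite[Proposition 4.14]{Gr}. Hence it is zero.
\end{proof}

\begin{example}
Let $E=X_0(11)$ and let $p\geq7$ be a prime of good ordinary reduction. Then $\bar\varrho$ is surjective and $L(E,1)/\Omega_+=1/5$. As $5$ divides $\#E(\mathbb F_p)$, we have $a_p\not\equiv1\bmod p$. So $L_p(E)$ is a unit, and Theorem \ref{thm:main} applies unconditionally to every finite Galois $p$-extension $L/\Q$. By the theorem of Scholz and Reichardt, every finite $p$-group occurs as $G$. Corollary \ref{cor:unit} applies whenever $p\nmid\#E(\mathbb F_\ell)$ for all $\ell\neq p$ that ramify in $L$.
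\end{example}

\end{document}
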